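# Limit laws for Euclidean bipartite matching: the two-sample Wasserstein distance under the null

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit distribution of the optimal matching cost between two independent samples from the same density on a convex domain. In dimension $d\ge5$ the cost is asymptotically Gaussian for every exponent $p\ge1$, and the rescaled variance converges to a positive constant. For $p=2$ we also treat the remaining dimensions: the limit is a series of centred chi-squares for $d=2,3$, and it is Gaussian, with a variance independent of the density, for $d=4$.

## 1. Introduction

Let $D\subset\mathbb R^d$, $d\ge2$, be bounded, open and convex. Let $\rho$ be a Lipschitz probability density on $D$ with $\inf\rho>0$. Let $\mu_n,\nu_n$ be the empirical measures of two independent samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$ from $\rho$. For $p\ge1$ put
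$$\mathcal W_n=W_p^p(\mu_n,\nu_n)=\frac1n\min_{\sigma\in S_n}\sum_i|X_i-Y_{\sigma(i)}|^p .$$
This is the Wasserstein two-sample statistic under the null hypothesis. It is also the cost of the random Euclidean bipartite matching problem [AKT].

**Theorem 1.** Let $d\ge5$ and $p\ge1$. There is $V=V(d,p,\rho)\in(0,\infty)$ such that $n^{1+2p/d}\operatorname{Var}\mathcal W_n\to V$ and
$$n^{1/2+p/d}\,(\mathcal W_n-\mathbb E\mathcal W_n)\Rightarrow N(0,V).$$

**Theorem 2.** Let $p=2$. Let $0<\lambda_1\le\lambda_2\le\cdots$ be the nonzero Neumann eigenvalues of $-\rho^{-1}\operatorname{div}(\rho\nabla\cdot)$ on $D$, and let $\mathcal N_k$ be independent standard Gaussians. Then
$$n(\mathcal W_n-\mathbb E\mathcal W_n)\Rightarrow 2\sum_{k\ge1}\frac{\mathcal N_k^2-1}{\lambda_k}\qquad(d=2,3),$$
$$\frac{n}{\sqrt{\log n}}(\mathcal W_n-\mathbb E\mathcal W_n)\Rightarrow N\Big(0,\frac{|D|}{4\pi^2}\Big)\qquad(d=4).$$
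In both cases the variances also converge.

### Previous results

Bigot, Cazelles and Papadakis [BCP], following Sommerfeld and Munk [SM], found null limit laws for transport costs on a fixed finite space, with the aim of building multivariate two-sample tests. For continuous laws, null limits are known in dimension one [dBGU] and for a fixed entropic regularization [GKRS, GLN]. The central limit theorem of del Barrio and Loubes [dBL] for the unregularized cost degenerates under the null. Finding the null limit is Problem 3 of the survey [dB+].

The strongest previous results that I know are the following.

* **One sample, uniform law on the torus, $p=2$.** Feng and Mordant [FM] found the limit law of $W_2^2(\mu_n,\mu)$ for $d=2,3,4$, after work of Ledoux [Le] on the linearized cost. For $d\ge5$, Feng [Fe] proved asymptotic normality and found the order of the variance.
* **Two samples, variance.** Goldman, Koch and Trevisan [GKT] proved $\operatorname{Var}\mathcal W_n\lesssim n^{-1-2(p-1)/d}(\log n)^C$ for uniform points on the torus, with $d\ge3$ and $p\ge2$. For $p=1$ the Efron–Stein inequality gives $O(1/n)$. Both bounds exceed the order in Theorem 1 by at least $n^{2/d}$.
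* **Two samples, mean.** Much more is known about the mean; see [AST, GT, Xu]. In particular, Xu [Xu] proved that it equals the mean of a semi-discrete transport cost with Dirichlet weights.

### What is new

To my knowledge, no limit law was known for two samples from a common density, for any $d\ge2$ and any $p\ge1$. Theorems 1 and 2 also allow a boundary and a nonuniform density. Theorem 1 covers every exponent, including the classical case $p=1$, and proves that the rescaled variance converges.

The case $p\ne2$, $d\le4$ is not treated here, nor are unequal sample sizes.

A permutation plan has relative entropy $\log n$ with respect to $\mu_n\otimes\nu_n$. So the Sinkhorn divergence and the Sinkhorn loss of [BCP], with parameter $\varepsilon_n$, differ from $\mathcal W_n$ by at most $\varepsilon_n\log n$. They have the limit laws above whenever $\varepsilon_n\log n=o(\sqrt{\operatorname{Var}\mathcal W_n})$.

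### Method

As a function of one sample point, the cost is a Kantorovich potential $G$. By Xu's lemma, $G$ has the law of a semi-discrete potential with Dirichlet masses (§2). As in [Fe], dimension four is critical because the response of $G$ to the masses behaves like a Green function. There are three further ingredients.

1. A Schatten-norm bound on this response, valid for every $p\ge1$. It involves displacements only through their $(p-1)$-th power (§§3–4).
2. The symmetry between the two samples. It bounds the $p$-th power of the displacement by the fluctuations of $G$, so the estimates close without any regularity theory for transport maps (§4).
3. A proof that the partner of a typical point is determined by the nearby points (§5).

## 2. The potential $G$

Throughout, $n$ is large. Constants in $\lesssim$ may depend on $d,p,D,\rho$ and on exponents, but not on $n$.

We dilate space by $L=n^{1/d}$. Put $\Omega=LD$ and $m(dx)=\rho(x/L)\,dx$, a measure of mass $n$ on $\Omega$. From now on the $X_i,Y_j$ have law $m/n$. With $c(z)=|z|^p$, the total cost is
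$$F=\min_\sigma\sum_ic(X_i-Y_{\sigma(i)})=nL^p\,\mathcal W_n ,$$
and $\sigma$ denotes the minimizer. For a random function $u$ on $\Omega$ we write
$$\|u\|_q=\Big(\frac1n\mathbb E\int|u|^q\,dm\Big)^{1/q}.$$

For $y\ne y'$, the function $c(\cdot-y)-c(\cdot-y')$ is analytic and nonconstant on $\mathbb R^d\setminus\{y,y'\}$. Its level sets are therefore null, and all optimal matchings below are almost surely unique.

We use the Efron–Stein inequality in the form $\operatorname{Var}\Phi\le\sum_i\mathbb E(\Phi-\Phi_i)^2$, where $\Phi_i$ is any function not depending on the $i$-th independent variable. With $\mathcal M$ the Hardy–Littlewood maximal operator, we also use the pointwise inequalities [BH]
$$\begin{aligned}|u(y)-u(x)|&\lesssim|x-y|\,\big(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(y)\big),\\ |u(y)-u(x)-\nabla u(x)\cdot(y-x)|&\lesssim|x-y|^2\big(\mathcal M|\nabla^2u|(x)+\mathcal M|\nabla^2u|(y)\big).\end{aligned}\tag{2.1}$$
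They hold everywhere for smooth $u$, and for $x,y$ outside a null set for Sobolev $u$.

Fix distinct sites $y_1,\dots,y_n\in\Omega$ and write $c_j=c(\cdot-y_j)$. For $g\in\mathbb R^n$ and $x\in\mathbb R^d$ let
$$G_g(x)=\min_j\,(c_j(x)-g_j).$$
An index attaining the minimum is called *tight* for $x$. For almost every $x$ there is exactly one, denoted $j_g(x)$. The *cells* are the sets $\{j_g=j\}\cap\Omega$, and $a_j(g)$ denotes their $m$-masses.

Given a set $I$ of $n-1$ points, let $F_j$ be the least cost of matching $I$ to the sites other than $y_j$. Put $g^I=(-F_j)_j$. The Dirichlet law in the next lemma, and the counting argument for it, are due to Xu [Xu, §2]. We include a proof for completeness.

**Lemma 3.** (a) Every edge of a matching that attains some $F_k$ is tight for $g^I$.

(b) If the points of $I$ are independent with law $m/n$, then $a(g^I)/n$ is uniform on the simplex.

*Proof.* (a) Let $(x,y_j)$ be such an edge, and let $l$ be any index. Superpose this matching and one attaining $F_l$, and replace the edge $(x,y_j)$ by $(x,y_l)$. In the resulting multigraph, $y_j$ and $y_k$ have degree one and all other vertices have degree two. Colouring edges alternately splits it into a matching that omits $y_j$ and one that omits $y_k$. Hence $F_j+F_k\le F_k+F_l-c_j(x)+c_l(x)$, which is the claim.

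(b) Take $N\ge n$ independent points. For each subset $I$ of size $n-1$, let $N^I_j$ count the points outside $I$ that lie in the $j$-th cell of $g^I$.

Points outside $I$ almost surely have one tight index. By (a), points of $I$ have at least two. So for $I'\ne I$ the vector $g^{I'}-g^I$ is not constant. Let $S$ be the set of indices where it is maximal.

A point with some $g^I$-tight index in $S$ has all its $g^{I'}$-tight indices in $S$. By (a) with $k\notin S$, at least $\sum_SN^I_j+|S|$ points have the first property. By (a) with $k\in S$, at most $\sum_SN_j^{I'}+|S|-1$ points have the second. Hence $N^I\ne N^{I'}$.

There are $\binom N{n-1}$ subsets, and equally many nonnegative integer vectors with sum $N-n+1$. So $I\mapsto N^I$ is a bijection. By exchangeability, $N^I$ is uniform on these vectors for each fixed $I$. Now let $N\to\infty$ and use the law of large numbers. ∎

From now on take $y_j=Y_j$ and $I=\{X_1,\dots,X_{n-1}\}$. Let $g$ be $g^I$ plus the constant that makes $G=G_g$ satisfy $\int G\,dm=0$. Write $C_j$ for the cells and $a_j$ for their masses, and put
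$$T(x)=Y_{j_g(x)},\quad v(x)=T(x)-x,\quad \nu_a=\sum_ja_j\delta_{Y_j},\quad \bar G=\mathbb EG,\quad\tilde G=G-\bar G .$$
Thus $\nabla G=-\nabla c(v)$, and $T$ pushes $m$ to $\nu_a$. Write $X=X_n$, which is independent of $G$. We have the following facts.

* **(P1)** $F-G(X)$ does not depend on $X$, and $Y_{\sigma(n)}=T(X)$. All edges of $\sigma$ are tight for $g$.
* **(P2)** The pair $(X,T(X))$ has the law of a uniformly chosen edge of $\sigma$. This law is symmetric, as one sees by exchanging the two samples. Both marginals are $m/n$.
* **(P3)** The vector $a/n$ is uniform on the simplex and independent of $(Y_j)$. In particular $\mathbb Ea_j^s\lesssim1$ for each $s>-1$.

## 3. Response of the potential to the masses

### A local energy inequality

The next lemma is deterministic and holds for any number of distinct sites. Its proof uses entropic smoothing, a device familiar from stability theory for semi-discrete transport (see [De]).

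Put $v_g(x)=y_{j_g(x)}-x$. For a compactly supported Lipschitz function $\chi\ge0$ let
$$\mathcal J_g(\chi)=\int_{\mathbb R^d}\big(\chi|v_g|^{p-2}+|\nabla\chi|\,|v_g|^{p-1}\big)\,dx .$$
For fixed sites this is bounded and continuous in $g$.

**Lemma 4.** (a) For each $a$ with positive entries and sum $n$, there is a unique $g=g(a)$ with $a(g)=a$ and $\int G_g\,dm=0$. It is locally Lipschitz in $a$.

(b) Suppose $g(\cdot)$ is differentiable at $a$. For $b$ with $\sum_jb_j=0$, let $h^b$ be its derivative in direction $b$, and put $H_b(x)=h^b_{j_g(x)}$. Then $\int H_b\,dm=0$, and $\langle b,b'\rangle_{\mathcal H}=b'\cdot h^b$ is a symmetric nonnegative form. If $U_i\subset\Omega$ are open convex sets with bounded overlap and $\chi_i\ge1$ on $U_i$, then
$$\sum_i\frac{\big(\inf_{t\in\mathbb R}\int_{U_i}|H_b-t|\,dx\big)^2}{(\operatorname{diam}U_i)^2\,\mathcal J_g(\chi_i)}\lesssim\|b\|_{\mathcal H}^2 .\tag{3.1}$$

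*Proof.* For arbitrary $g$ and $g'=g+h$, put $H=G_g-G_{g'}$ and $e=h_{j_{g'}}-h_{j_g}$. By definition of the minima, $h_{j_g}\le H\le h_{j_{g'}}$. So $e\ge0$, and $\int e\,dm=h\cdot(a(g')-a(g))$. We claim that if $\chi\ge1$ on $U$, then
$$\Big(\int_U|\nabla H|\,dx\Big)^2\lesssim\int_Ue\,dx\ \int_0^1\mathcal J_{g+th}(\chi)\,dt .\tag{3.2}$$

Let $G^\epsilon_t=-\epsilon\log\sum_j\exp(-(c_j-g_j-th_j)/\epsilon)$, and let $\langle\cdot\rangle$ be the corresponding Gibbs average over $j$. Differentiation gives $\partial_tG^\epsilon_t=-\langle h\rangle$, $\nabla G_t^\epsilon=\langle\nabla c\rangle$ and
$$-\partial_t^2G_t^\epsilon=\tfrac1\epsilon\operatorname{Var}(h),\quad \partial_t\nabla G_t^\epsilon=\tfrac1\epsilon\operatorname{Cov}(h,\nabla c),\quad\langle\Delta c\rangle-\Delta G_t^\epsilon=\tfrac1\epsilon\operatorname{tr}\operatorname{Cov}(\nabla c).$$
Hence $|\partial_t\nabla G^\epsilon_t|^2\le(-\partial_t^2G_t^\epsilon)(\langle\Delta c\rangle-\Delta G_t^\epsilon)$, and both factors are nonnegative.

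Apply Cauchy–Schwarz on $U\times[0,1]$, insert $\chi$ in the second factor, and integrate by parts. This is legitimate because $c$ is locally Lipschitz and in $W^{2,1}_{\rm loc}$. We get
$$\Big(\int_U|\nabla G_1^\epsilon-\nabla G_0^\epsilon|\Big)^2\le\int_U\big(\langle h\rangle_{t=1}-\langle h\rangle_{t=0}\big)\cdot\int_0^1\!\!\int\big(\chi\langle\Delta c\rangle+\nabla\chi\cdot\langle\nabla c\rangle\big).$$
Letting $\epsilon\to0$ proves (3.2), by dominated convergence.

(a) By Kantorovich duality, $a\cdot g+\int G_g\,dm$ has a maximizer, and every maximizer satisfies $a(g)=a$. Let $g$ and $g+h$ be normalized solutions for $a$ and $a'$. Apply (3.2) and the $L^1$ Poincaré inequality on $\Omega$. With $C$ depending on the sites and on $\Omega$,
$$|h|\min_ja_j\le\int|h_{j_g}|\,dm\le\int(|H|+e)\,dm\le C(|h||a'-a|)^{1/2}+|h||a'-a| .$$
This gives uniqueness and the local Lipschitz bound.

(b) The maximum of the dual problem is a convex function of $a$, whose gradient along the simplex is $g(a)$. So the form is symmetric and nonnegative.

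Take $g'=g(a+tb)$ and let $t\to0$. Then $H/t\to H_b$ boundedly and almost everywhere, so $\int H_b\,dm=0$. Also $t^{-2}\int e\,dm\to\|b\|^2_{\mathcal H}$. On a convex set, $\inf_s\int_U|H-s|\lesssim\operatorname{diam}U\int_U|\nabla H|$. Combining this with (3.2) and summing over $i$ gives (3.1). ∎

By (3.1), $H_b=0$ when $\|b\|_{\mathcal H}=0$. We may therefore regard $\mathcal H$ as a Hilbert space.

### Dyadic blocks

The convex body $\bar D$ is a bi-Lipschitz image of a cube. The images of the dyadic cubes, dilated by $L$, give nested partitions $\mathcal Q_r$ of $\Omega$ at the scales $r=L2^{-k}$, $k\ge0$. We call their elements *blocks*. A block has diameter at most $C_0r$ and mass $\asymp r^d$. Let $r_0\in[1,2)$ be one of these scales, and call its blocks *unit blocks*. Sums over scales are always dyadic.

Write $u_Q$ for the $m$-average of $u$ on $Q$, and let $P_ru=u_Q$ on each $Q\in\mathcal Q_r$. For $Q,Q'\in\mathcal Q_r$, write $Q\sim Q'$ if $\operatorname{dist}(Q,Q')\le2C_0r$. On $Q$ define
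$$\operatorname{osc}_ru=\max_{Q'\sim Q}|u_Q-u_{Q'}| .$$
Then $|P_ru-P_{2r}u|\le\operatorname{osc}_ru$.

Call $u\ge0$ *tame* if $\sup_Qu\lesssim\inf_Qu$ on every unit block. For a unit block, $\sum_{Y_j\in Q}(1+a_j)$ and $\#\{i:X_i\in Q\}$ have bounded moments of all orders. So Hölder's inequality gives, for any random tame $u$ and $0<s<t$,
$$\frac1n\mathbb E\Big[\sum_j(1+a_j)u(Y_j)^s+\sum_iu(X_i)^s\Big]\lesssim\|u\|_t^s .\tag{3.3}$$

For $Q\in\mathcal Q_r$ pick $z_Q\in Q$ and let $U_Q=\Omega\cap B(z_Q,5C_0r)$. This set contains every $Q'\sim Q$. Let $\chi_Q=(1-\operatorname{dist}(\cdot,U_Q)/r')_+$, where $r'=r$ if $p=2$ and $r'=\min(r,1)$ otherwise. Define $J_r=r^{-d}\mathcal J_g(\chi_Q)$ on $Q$. Then (3.1) gives
$$\sum_{Q\sim Q'\in\mathcal Q_r}\frac{r^d\big((H_b)_Q-(H_b)_{Q'}\big)^2}{r^2J_r(Q)}\lesssim\|b\|_{\mathcal H}^2 .\tag{3.4}$$

**Lemma 5.** There is a tame random function $\kappa\ge1$ with the following properties, for all $t\ge1$.

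1. $\|\kappa\|_t\lesssim1+\|v\|_s^{p-1}$ whenever $s>1$ and $s\ge(p-1)t$.
2. $J_r\lesssim\kappa/r$ for $r\le r_0$, and $\|J_r\|_t\lesssim\|\kappa\|_t$ for $r\ge r_0$. If $p=2$, then $J_r\lesssim1+\kappa/r$ for all $r$.
3. $|G-P_{r_0}G|\lesssim\kappa$ everywhere in $\Omega$.
4. The averages $\kappa_j$ of $\kappa$ over the cells $C_j$ satisfy $\frac1n\mathbb E\sum_j\kappa_j^s\lesssim\|\kappa\|_t^s$ for $1\le s<t$.

*Proof.* If $p=1$, put $\Lambda=1$. If $p>1$, fix $\epsilon>0$ with $2(\frac12+2\epsilon)^p<1$. Let $\mathcal T$ be the set of pairs $(x,Y_j)$ such that $j$ is tight for $x\in\mathbb R^d$ and $\operatorname{dist}(x,\Omega)\le\epsilon|x-Y_j|$. Put
$$\Lambda(z)=1\vee\sup_{(x,y)\in\mathcal T}\big(|x-y|-\tfrac12|z-x|\big).$$
This function is $\frac12$-Lipschitz. For $x\in\mathbb R^d$ and $z\in\Omega$, whether or not $(x,T(x))\in\mathcal T$,
$$|v(x)|^{p-1}\lesssim(\Lambda(z)+|x-z|)^{p-1}.\tag{3.5}$$
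On each unit block, let $N$ be the number of $Y_j$ within distance $10C_0+3$ of that block. All norms $\|N\|_t$ are bounded. Set $\kappa=\Lambda^{p-1}+N$.

(1) We may assume $p>1$. We use the monotonicity argument behind $L^\infty$ bounds for transport [BJR]. Let $(x,y)\in\mathcal T$ and $\lambda=|x-y|$, so that $\lambda\lesssim L$. By convexity, $\Omega\cap B(\frac{x+y}2,\epsilon\lambda)$ has volume $\gtrsim\lambda^d$. For $x'$ in this set, tightness gives
$$\lambda^p\le|x-T(x')|^p+|x'-y|^p.$$
By the choice of $\epsilon$, this forces $|v(x')|>\epsilon\lambda$. Pairs that contribute to $\Lambda(z)$ have $|z-x|\le2\lambda$. Hence $\Lambda\lesssim1+\mathcal M(|v|1_\Omega)$, and the maximal inequality gives (1).

(2) If $p=2$, then (3.5) gives $\mathcal J_g(\chi_Q)\lesssim r^d+r^{d-1}\inf_Q\Lambda$, which implies all three bounds. In general,
$$|v(x)|^{p-2}\le|v(x)|^{p-1}+\sum_j|x-Y_j|^{-1}1_{|x-Y_j|\le1},$$
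and the integral of $|x-y|^{-1}$ over any ball of radius $r$ is $\lesssim r^{d-1}$. With (3.5), this gives the bound for $r\le r_0$. For $r\ge r_0$ and $p\neq2$, cover the support of $\chi_Q$ by unit neighbourhoods of unit blocks. This gives $J_r(z)\lesssim r^{-d}\int_{B(z,Cr)}\kappa\,dm$, and hence the norm bound.

(3) This follows from (3.5), since $|\nabla G|=p|v|^{p-1}$.

(4) If $p>1$ and $x\in C_j$, then $|x-Y_j|\le\Lambda(x)$, so $\Lambda(x)\le2\Lambda(Y_j)$. Thus (3.3) handles the term $\Lambda^{p-1}$. By Jensen's and Young's inequalities, the $s$-th power of the average of $N$ over $C_j$ is at most
$$a_j^{-1/4}\Big(\int_{C_j}N^{4s}dm\Big)^{1/4}\le a_j^{-1/3}+\int_{C_j}N^{4s}dm .$$
The sum over $j$ has expectation $O(n)$. ∎

## 4. The size of the potential

**Lemma 6.** Let $2\le q\le4$ and $0<\delta<1$. Let $\ell$ be a deterministic bounded linear functional on $L^1(m)$, and define $b_\ell\in\mathcal H$ by $\ell(H_b)=\langle b_\ell,b\rangle_{\mathcal H}$. Then
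$$\mathbb E|\ell(\tilde G)|^q\lesssim\mathbb E\Big(\sum_ja_j^{1-\delta}(h_j^{b_\ell})^2\Big)^{q/2}.$$

*Proof.* By (P3) we may write $a_j=n\xi_j/S$, where the $\xi_j$ are independent standard exponentials and $S=\sum_j\xi_j$. By Lemma 4(a), $\Phi=\ell(\tilde G)$ is a bounded function of the independent pairs $(\xi_j,Y_j)$, and it is locally Lipschitz in $\xi$.

As $\xi_j\downarrow0$, $\Phi$ has a limit that does not depend on $Y_j$. Indeed, $g$ stays bounded, because $|g_k-g_l|\le(\operatorname{diam}\Omega)^p$. Any limit point has a null $j$-th cell. Its potential therefore agrees on $\Omega$ with the unique normalized potential for the other $n-1$ sites.

For a function $f$ of one variable, Cauchy–Schwarz gives
$$(f(t)-f(0^+))^2\lesssim e^{t/2}\int_0^ts^{1-\delta}e^{-s/2}f'(s)^2ds .$$
Integrating against $e^{-t}dt$ yields $\mathbb E(f(\xi_j)-f(0^+))^2\lesssim\mathbb E\,\xi_j^{1-\delta}f'(\xi_j)^2$. By Efron–Stein, $\mathbb E\Phi^2\lesssim\mathbb E\mathcal D$, where $\mathcal D=\sum_j\xi_j^{1-\delta}(\partial_{\xi_j}\Phi)^2$.

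The same argument applied to $|\Phi|^{q/2}$ gives
$$\mathbb E|\Phi|^q\lesssim\mathbb E\big[|\Phi|^{q-2}\mathcal D\big]+(\mathbb E\Phi^2)^{q/2}.$$
By Hölder's inequality, $\mathbb E|\Phi|^q\lesssim\mathbb E\mathcal D^{q/2}$.

Finally, $\partial_{\xi_j}a_k=\frac nS(1_{k=j}-a_k/n)$ and $\sum_ka_kh_k^{b_\ell}=0$. Hence $\partial_{\xi_j}\Phi=-\frac nSh_j^{b_\ell}$ almost surely. The factor $n/S$ is independent of $(a,Y)$ and has bounded moments. ∎

**Proposition 7.** Let $2\le q\le4$, let $\alpha,\beta\in(q,\infty)$ satisfy $\frac1\alpha+\frac1\beta=\frac1q$, and let $t>\max(\alpha,\beta)/2$. For $r\ge r_0$,
$$\|\operatorname{osc}_r\tilde G\|_q\lesssim r^{1-\frac d2+\frac d\alpha}\,\|J_r\|_t^{1/2}\Big(\|\kappa\|_t^{1/2}+\sum_{r_0\le s<L}s^{1-\frac d\alpha}\|J_s\|_t^{1/2}\Big).$$

*Proof.* Fix $\delta>0$, small in terms of $\alpha$ and $t$. Define operators from $\mathcal H$ to Euclidean spaces by
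$$(\mathsf Ab)_j=a_j^{(1-\delta)/2}h_j^b,\qquad(\mathsf B_rb)_{Q\sim Q'}=r^{d/2}\big((H_b)_Q-(H_b)_{Q'}\big).$$
Apply Lemma 6 to $\ell(u)=u_Q-u_{Q'}$, for which $b_\ell=r^{-d/2}\mathsf B_r^*e_{QQ'}$. For $q\ge2$, the $q$-th powers of the column norms of a matrix sum to at most the $q$-th power of its Schatten norm $S_q$. With Hölder's inequality for Schatten norms, this gives
$$n\|\operatorname{osc}_r\tilde G\|_q^q\lesssim r^{d-qd/2}\,\mathbb E\|\mathsf A\mathsf B_r^*\|_{S_q}^q\le r^{d-qd/2}\,\mathbb E\big[\|\mathsf A\|_{S_\alpha}^q\|\mathsf B_r\|_{S_\beta}^q\big].\tag{4.1}$$

We use the following observation repeatedly. If $\sum_i(\mathsf Bb)_i^2/w_i\lesssim\|b\|^2$ for all $b$, then $\mathsf B$ is $\operatorname{diag}(\sqrt{w_i})$ times a bounded operator. Consequently $\|\mathsf B\|_{S_\beta}^\beta\lesssim\sum_iw_i^{\beta/2}$. Applied to (3.4), this gives
$$\big(\mathbb E\|\mathsf B_r\|_{S_\beta}^\beta\big)^{1/\beta}\lesssim n^{1/\beta}r^{1-d/\beta}\|J_r\|_t^{1/2}.\tag{4.2}$$

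To bound $\mathsf A$, note that $h^b_j$ is the average of $H_b$ over $C_j$, and that
$$H_b=(H_b-P_{r_0}H_b)+\sum_{r_0\le s<L}(P_s-P_{2s})H_b .$$
Write $\mathsf A=\mathsf A_0+\sum_s\mathsf A_s$ accordingly.

Let $\varpi=a_j^{-\delta}$ on $C_j$. Then $\|\varpi\|_{1/\delta}=1$. By Jensen's inequality,
$$|\mathsf A_sb|^2\le\int\varpi\,(\operatorname{osc}_sH_b)^2dm\lesssim\sum_{Q\sim Q'}\varpi_Q(\mathsf B_sb)^2_{QQ'} .$$
So $\|\mathsf A_s\|_{S_\alpha}^\alpha\lesssim s^{\alpha-d}\int(J_s\,P_s\varpi)^{\alpha/2}dm$. For small $\delta$, Hölder's inequality gives
$$\big(\mathbb E\|\mathsf A_s\|_{S_\alpha}^\alpha\big)^{1/\alpha}\lesssim n^{1/\alpha}s^{1-d/\alpha}\|J_s\|_t^{1/2}.\tag{4.3}$$

For $s<r_0$, (3.4) and Lemma 5(2) give $\int(\operatorname{osc}_sH_b)^2\kappa^{-1}dm\lesssim s\|b\|_{\mathcal H}^2$. Summing the square roots over these scales,
$$\int(H_b-P_{r_0}H_b)^2\kappa^{-1}dm\lesssim\|b\|_{\mathcal H}^2.$$
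Cauchy–Schwarz on each cell now gives $\sum_j(\mathsf A_0b)_j^2/(\kappa_ja_j^{-\delta})\lesssim\|b\|^2_{\mathcal H}$. By Lemma 5(4), (P3) and Hölder's inequality,
$$\mathbb E\|\mathsf A_0\|_{S_\alpha}^\alpha\lesssim\mathbb E\sum_j(\kappa_ja_j^{-\delta})^{\alpha/2}\lesssim n\|\kappa\|_t^{\alpha/2}.\tag{4.4}$$
Insert (4.2)–(4.4) into (4.1), using Hölder's inequality once more. ∎

### Closing the estimates by symmetry

For $0\le\theta<1$ define the tame function
$$\Gamma_\theta=\kappa+\mathbb E\kappa+\sum_{r\ge r_0}r^{-\theta}\operatorname{osc}_r\tilde G .$$
Lemma 5(3), and telescoping up to the scale $1+|x-y|$, give for all $x,y\in\Omega$
$$|\tilde G(x)-\tilde G(y)|\lesssim(1+|x-y|)^\theta\big(\Gamma_\theta(x)+\Gamma_\theta(y)\big).$$

Since $G(Y_j)\le-g_j$, we have $|v(X)|^p\le G(X)-G(T(X))$. On the event $\{\bar G(X)\le\bar G(T(X))\}$, the right side is at most $\tilde G(X)-\tilde G(T(X))$. On this event, therefore,
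$$|v(X)|^{p-\theta}\lesssim\Gamma_\theta(X)+\Gamma_\theta(T(X)).$$
By (P2), this event carries at least half of every moment of $|v(X)|$. With (3.3) we obtain
$$\|v\|_{(p-\theta)s}^{p-\theta}\lesssim\|\Gamma_\theta\|_q\qquad(1\le s<q).\tag{4.5}$$

Symmetry also controls the mean. Put $\phi_n(y)=\bar G(Ly)$ on $D$. For $w\in C_c^\infty(D;\mathbb R^d)$ let $w_L(x)=Lw(x/L)$. Integration by parts and (P2) give, with $v=v(X)$,
$$\int_D\phi_n\operatorname{div}(\rho w)=\mathbb E\big[w_L(X)\cdot\nabla c(v)\big]=\tfrac12\mathbb E\big[(w_L(X)-w_L(X+v))\cdot\nabla c(v)\big].\tag{4.6}$$

We combine this with Nečas's inequality [Ga, §III.3]. Since $\rho$ and $1/\rho$ are Lipschitz, it says that for $1<q<\infty$ and $\int u\rho=0$,
$$\|u\|_{L^q(D)}\lesssim\sup\Big\{\int_Du\operatorname{div}(\rho w):w\in C_c^\infty,\ \|\nabla w\|_{L^{q/(q-1)}}\le1\Big\}.\tag{4.7}$$
Apply (2.1) to $w_L$ in (4.6), and recall that both $X$ and $X+v$ have law $m/n$. Then (4.7) gives
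$$\|\bar G\|_q\lesssim\|v\|_{pq}^p .\tag{4.8}$$

For $d\le4$ define $\omega_n=L^{4-d}$ if $d=2,3$, and $\omega_n=\log n$ if $d=4$.

**Proposition 8.** (a) If $d\ge5$ and $p\ge1$, there is $q>2$ such that
$$\|G\|_q+\|v\|_{pq}+\|\kappa\|_q\lesssim1,\qquad\|P_r\tilde G\|_2\lesssim r^{-1/3}\quad(r\ge r_0).$$

(b) If $d\le4$ and $p=2$, then $\|v\|_2\lesssim\log n$, and there is $s>4$ with $\|v\|_s^4=o(\omega_n)$. For $d=4$, in fact $\|v\|_s\lesssim1$.

*Proof.* (a) Choose $2<q<\frac94<t$ with $(p-1)t\le pq$. Apply Proposition 7 with $\alpha=\beta=\frac92$. Since $\alpha<d$, the sum over $s$ converges, and
$$\|\operatorname{osc}_r\tilde G\|_{9/4}\lesssim r^{1-5d/18}\|\kappa\|_t\le r^{-1/3}\|\kappa\|_t .$$
By (4.5) and Lemma 5(1),
$$\|v\|_{pq}^p\lesssim\|\Gamma_0\|_{9/4}\lesssim\|\kappa\|_t\lesssim1+\|v\|_{pq}^{p-1}.$$
All these quantities are finite, so they are all $O(1)$. Since $P_L\tilde G=0$, we have $|\tilde G|\lesssim\Gamma_0$ and $|P_r\tilde G|\le\sum_{s\ge r}\operatorname{osc}_s\tilde G$. Together with (4.8), this proves (a).

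(b) Take $(\alpha,\beta,q,t)=(\frac{15}4,5,\frac{15}7,3)$ in Proposition 7.

If $d=4$, then $\alpha<d$, and $\|\operatorname{osc}_r\tilde G\|_q\lesssim r^{1/15}\|\kappa\|_3$. Take $\theta=\frac1{10}$ and note that $(2-\theta)q>4$. For some $s>4$, (4.5) then gives
$$\|v\|_s^{19/10}\lesssim\|\kappa\|_3\lesssim1+\|v\|_s .$$
Hence $\|v\|_s\lesssim1$.

If $d=2,3$, the bound $\|v\|_2^2=\mathbb EF/n\lesssim\log^2n$ is known. For example, by [GS, Theorem 1.1], outside an event of probability $O(n^{-2})$ the two samples can be matched with all edges of length $O(\log n)$.

Since $|v|\lesssim L$ on $\Omega$, it follows that $\|\kappa\|_3\lesssim L^{2/5}$, and
$$\|J_r\|_3\lesssim1+L^{2/5}/r\lesssim(L/r)^{2/5}.$$
We have $\frac15\le1-\frac d\alpha<\frac12$. By the first of the two bounds just displayed, the bracket in Proposition 7 is $\lesssim L^{1-d/\alpha}$. Hence
$$\|\operatorname{osc}_r\tilde G\|_q\lesssim r^{1-\frac d2+\frac d\alpha}(L/r)^{1/5}L^{1-\frac d\alpha}\le L^{2-d/2}(r/L)^{1/10}.$$
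Now (4.5) with $\theta=0$ gives $\|v\|_{4.2}^4\lesssim L^{4-d}$. Interpolating with $\|v\|_2\lesssim\log n$ gives $\|v\|_{4.1}^4=o(L^{4-d})$. ∎

For $d\ge5$, (P1) and Efron–Stein already give the sharp bound $\operatorname{Var}F\le2n\|G\|_2^2\lesssim n$.

## 5. The optimal matching is local

In this section and the next, $d\ge5$.

Fix $K\ge1$ and lay down a cubic grid of side $K^2$, with an independent uniform shift. Consider partial matchings whose edges stay inside single cubes. Let $\tau$ be the one minimizing
$$\operatorname{cost}(\tau)+K\cdot\#\{\text{unmatched points}\}.$$
In each cube, $\tau$ depends only on the points of that cube.

**Proposition 9.** $\displaystyle\lim_{K\to\infty}\limsup_{n\to\infty}\mathbb P(\tau(n)\ne\sigma(n))=0$, where being unmatched counts as a disagreement.

The proof rules out long alternating paths of disagreement. Krishnan and Ray [KR] study such paths in the disordered monomer–dimer model. Here we exclude them by playing the bound on the potential against anti-concentration.

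*Proof.* By exchangeability it is enough to bound the expected fraction of indices $i$ with $\tau(i)\ne\sigma(i)$.

**Step 1: $\tau$ is almost tight.** Give each point a dual value $f$, namely $G(X_i)$ for $X_i$ and $g_j$ for $Y_j$. The slacks
$$s_{ij}=c(X_i-Y_j)-G(X_i)-g_j$$
are nonnegative and vanish on $\sigma$. In particular $F=\sum f$.

By Lemma 5(3), (3.3) and Proposition 8(a), $\mathbb E\sum_iG(X_i)^2\lesssim n$. Also $g_{\sigma(i)}=c(X_i-Y_{\sigma(i)})-G(X_i)$ and $\|v\|_{2p}\lesssim1$. Hence $\mathbb E\sum f^2\lesssim n$.

Let $N_c$ count the edges of $\sigma$ that cross the grid, and let $N_u$ count the points unmatched by $\tau$. Averaging over the shift gives $\mathbb EN_c\lesssim n/K^2$. Comparing $\tau$ with the non-crossing part of $\sigma$ gives
$$\operatorname{cost}(\tau)+KN_u\le F+2KN_c.$$
The total slack $\mathcal S$ of $\tau$ therefore satisfies
$$\mathcal S=\operatorname{cost}(\tau)-F+\sum_{\rm unmatched}f\le2KN_c+\sum_{\rm unmatched}(f-K)\le2KN_c+\frac1{4K}\sum f^2 .$$
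Thus $\mathbb E(N_c+N_u+\mathcal S)\lesssim n/K$ and $\mathbb E\operatorname{cost}(\tau)\lesssim n$.

**Step 2: disagreements lie on long paths.** The partial injection $i\mapsto\sigma^{-1}(\tau(i))$ splits the indices of disagreement into paths and cycles. Each path ends at a point unmatched by $\tau$. Each cycle contains a crossing edge of $\sigma$, since otherwise both matchings would be optimal on it, contradicting uniqueness.

Write $i_l$, $l\in\mathbb Z$, for the iterates of $i$. Fix an integer $M$. Call $i$ *regular* if the $i_l$ with $|l|\le2^M$ are defined and distinct. At most $2^{M+1}(N_u+N_c)$ indices of disagreement are not regular.

**Step 3: a tapered alternating sum is small.** For regular $i$ and $k\in\{2,4,\dots,2^M\}$ put
$$W_{i,k}=\sum_{|l|<k}\Big(1-\frac{|l|}k\Big)\big[c(X_{i_l}-Y_{\tau(i_l)})-c(X_{i_l}-Y_{\sigma(i_l)})\big].$$
With $\gamma_l=g_{\sigma(i_l)}$, the square bracket equals $\gamma_{l+1}-\gamma_l+s_{i_l\tau(i_l)}$. Summation by parts gives $W_{i,k}=W'_{i,k}+W''_{i,k}$, where
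$$W'_{i,k}=\frac1k\Big(\sum_{l=1}^k\gamma_l-\sum_{l=1-k}^0\gamma_l\Big),\qquad\sum_i|W''_{i,k}|\le k\,\mathcal S .$$

The filter that defines $W'_{i,k}$ has symbol $O(\min(k|\vartheta|,(k|\vartheta|)^{-1}))$ on $[-\pi,\pi]$. The squares of these bounds have a bounded sum over dyadic $k$. Apply Plancherel's theorem on each cycle, and on each path extended by zero. This gives
$$\sum_k\sum_i(W'_{i,k})^2\lesssim\sum_jg_j^2.$$
So some deterministic $k$ has $\mathbb E\sum_i(W'_{i,k})^2\lesssim n/M$. For this $k$ and any $\epsilon>0$,
$$\frac1n\mathbb E\,\#\{i\text{ regular}:|W_{i,k}|>\epsilon\}\lesssim\frac1{M\epsilon^2}+\frac{2^M}{K\epsilon}.$$

**Step 4: that sum is unlikely to be small.** Fix $i$, and condition on the grid and on all points except $X_i$. Suppose that $\sigma(i)=j$ and $\tau(i)=j'\ne j$. The rest of $\sigma$ is then the optimum with $X_i,Y_j$ deleted, and the rest of $\tau$ is the optimum with $X_i,Y_{j'}$ deleted. Neither depends on the position of $X_i$. So if $i$ is regular,
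$$W_{i,k}=c(X_i-Y_{j'})-c(X_i-Y_j)+w_{jj'},$$
where $w_{jj'}$ does not depend on $X_i$.

Define
$$\beta_{\epsilon,R}(z)=\sup_{w\in\mathbb R}\big|\{x\in B(0,R):|c(x-z)-c(x)+w|\le\epsilon\}\big| .$$
For $z\ne0$ this tends to $0$ with $\epsilon$, because the level sets are null.

Consider the event that $i$ is regular, $|W_{i,k}|\le\epsilon$, and both edges at $X_i$ are shorter than $R$. A union bound over $(j,j')$ shows that its probability is
$$\lesssim\frac1n\sum_{j\ne j'}\mathbb E\big[\beta_{\epsilon,R}(Y_{j'}-Y_j);\,|Y_{j'}-Y_j|\le2R\big]\lesssim\int_{|z|\le2R}\beta_{\epsilon,R}(z)\,dz .$$
The expected fraction of indices with a longer edge is $O(R^{-p})$.

Altogether,
$$\mathbb P(\tau(n)\ne\sigma(n))\lesssim R^{-p}+\int_{|z|\le2R}\beta_{\epsilon,R}+\frac1{M\epsilon^2}+\frac{2^M}{K\epsilon}+\frac{2^M}K .$$
Choose $R$, then $\epsilon$, then $M$, then $K$. ∎

## 6. Proof of Theorem 1

Let $\eta$ be the two-coloured configuration $(\{X_i\}_{i<n},\{Y_j\}_{j\le n})$. A *local field* is a random function $x\mapsto\Psi(\eta-x)$. Here $\Psi$ is bounded, measurable and independent of $n$, and it depends only on the points in a fixed ball.

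We use the following standard fact, called the *Poisson limit* below. Fix $y\in D$ and take $tn+o(n)$ independent points of law $m/n$. In a ball of fixed radius around $Ly$, recentred at the origin, they converge in total variation to a Poisson process of intensity $t\rho(y)$.

**Proposition 10.** For each $\epsilon>0$ there are a bounded continuous function $\phi$ on $D$ and a local field $\Psi$ with
$$\limsup_n\|G-\phi(\cdot/L)-\Psi\|_2\le\epsilon .$$

*Proof.* **The gradient.** Let $v'(x)$ be the displacement of $X_n$ under $\tau$ when $X_n=x$. Set it to zero if $X_n$ is unmatched or its edge is longer than $R$, and put $\nabla c(0)=0$.

Fix $\epsilon'>0$. By Propositions 8(a) and 9, we can choose $R$ and then $K$ so that, for large $n$,
$$\big\|(1+|v|^p+|v'|^p)1_{v\ne v'}\big\|_2\le\epsilon' .\tag{6.1}$$
The average of $-\nabla c(v')$ over the grid shift is a local field. So $\nabla G$ can be approximated arbitrarily well in $\|\cdot\|_2$ by local fields.

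**The mean.** We show that $\phi_n=\bar G(L\,\cdot)$ converges in $L^2(D)$.

On $\{v'\ne0\}$, the law of $X+v'(X)$ is dominated by $m/n$, because each $Y_j$ is matched at most once. By (2.1) and (6.1), replacing $v$ by $v'$ in the last expression of (4.6) therefore costs $O(\epsilon'\|\nabla w\|_{L^2})$.

On $\{v'\neq0\}$ the pair $(X,v'(X))$ has density $\pi_n(x,z)/n$, where
$$\pi_n(x,z)=\rho\big(\tfrac xL\big)\rho\big(\tfrac{x+z}L\big)\,\mathbb P(\tau(n)=n\mid X_n=x,\,Y_n=x+z)\,1_{|z|\le R}.$$
After the replacement, the right side of (4.6) thus equals $\int_D\nabla w:\Sigma_n$, with
$$\Sigma_n(y)=-\frac12\int_0^1\!\!\int\nabla c(z)\otimes z\ \pi_n(Ly-tz,z)\,dz\,dt .$$
The functions $\Sigma_n$ are uniformly bounded, and they converge pointwise on $D$ by the Poisson limit. Applying (4.7) to $\phi_n-\phi_{n'}$ gives
$$\limsup_{n,n'\to\infty}\|\phi_n-\phi_{n'}\|_{L^2}\lesssim\epsilon'.$$
Since $\epsilon'$ is arbitrary, $\phi_n$ converges in $L^2(D)$ to some $\phi_\infty$.

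**The potential.** Let $\chi_s$ be a smooth mollifier supported in $B(0,s)$. For fixed $s$, the layer of width $s$ along $\partial\Omega$ is negligible as $n\to\infty$, because $\|G\|_q\lesssim1$ with $q>2$. Away from this layer,
$$G(x)=\bar G*\chi_s(x)+\tilde G*\chi_s(x)+\int\!\!\int_0^1z\cdot\nabla G(x-tz)\,\chi_s(z)\,dt\,dz .$$

The first term differs from $\phi_\infty(\cdot/L)$ by $o(1)$ in $\|\cdot\|_2$. For fixed $s$, the last term can be approximated by local fields, since $\nabla G$ can.

For the middle term, take a scale $r\asymp\sqrt s$. The function $\tilde G-P_r\tilde G$ has $m$-mean zero on each block of $\mathcal Q_r$, and $\chi_s(x-\cdot)/\rho(\cdot/L)$ has Lipschitz constant $O(s^{-d-1})$. So the middle term has norm
$$\lesssim\|P_r\tilde G\|_2+\frac rs\|\tilde G\|_2\lesssim s^{-1/6}.$$
Choose $s$ large, and approximate $\phi_\infty$ by a bounded continuous function. ∎

We now apply the martingale method, as in Kesten and Lee [KL].

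List the points as $(Z_1,\dots,Z_{2n})=(X_1,\dots,X_n,Y_1,\dots,Y_n)$, with natural filtration $\mathcal F_i$. Let $G_i=F-\mathbb E[F\mid Z_l,\ l\ne i]$. By (P1), $G_n=G(X)$, and by symmetry every $G_i$ has the same law. Moreover
$$F-\mathbb EF=\sum_{i=1}^{2n}\Delta_i,\qquad\Delta_i=\mathbb E[G_i\mid\mathcal F_i],$$
and the $\Delta_i$ are martingale differences. Since $\mathbb E|\Delta_i|^q\lesssim1$ with $q>2$, we have $\mathbb E\max_i\Delta_i^2=o(n)$.

**Convergence of the quadratic variation.** Take $\phi$ and $\Psi$ from Proposition 10. Let $G_i'=\phi(Z_i/L)+\Psi(\eta_i-Z_i)$, where $\eta_i$ is the configuration without $Z_i$, with colours exchanged if $i>n$. Put $\Delta_i'=\mathbb E[G_i'\mid\mathcal F_i]$. For large $n$, both $G_i-G_i'$ and $\Delta_i-\Delta_i'$ have $L^2$ norm at most $2\epsilon$.

The variable $\Delta_i'$ is bounded. It depends only on $Z_i$ and on the earlier points within a fixed distance of $Z_i$. When one point is resampled, the number of $\Delta_i'$ that change has a bounded second moment. So Efron–Stein gives $\operatorname{Var}\sum_i(\Delta_i')^2=O_\epsilon(n)$.

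Next, $\mathbb E(\Delta_i')^2=\mathbb E[G_i'G_i'']$, where $G_i''$ is obtained from $G_i'$ by resampling the later points. By the Poisson limit, this converges whenever $i/n\to t\in(0,2)\setminus\{1\}$. Hence $\frac1n\sum_i(\Delta_i')^2$ converges in $L^2$ to a constant.

The square roots of $\frac1n\sum_i\Delta_i^2$ and $\frac1n\sum_i(\Delta'_i)^2$ differ by $O(\epsilon)$ in $L^2$. As $\epsilon$ is arbitrary, $\frac1n\sum_i\Delta_i^2$ converges in $L^1$ to a constant $V$.

Thus $\operatorname{Var}F/n\to V$. The martingale central limit theorem [HH, Theorem 3.2] gives $(F-\mathbb EF)/\sqrt n\Rightarrow N(0,V)$.

**Positivity of $V$.** We have $\mathbb P(|v(X)|\le r)\lesssim r^d$ and $\|v\|_1\lesssim1$. So there are constants $0<c_1<c_2$ such that $c_1\le|v(X)|\le c_2$ with probability at least $\frac12$. On this event, every $x'\in\Omega\cap B(T(X),c_1/2)$ satisfies
$$G(X)-G(x')\ge|v(X)|^p-|x'-T(X)|^p\ge c_1^p/2 .$$
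Hence $\mathbb E\big[|G(X)|+\int_{B(X,2c_2)}|G|\,dm\big]\gtrsim1$, which gives $\|G\|_2\ge c_3>0$.

Let $i>(2-\delta)n$. With probability $1-O_\epsilon(\delta)$, no later point lies in the ball on which $G_i'$ depends. So $\|G_i'-\Delta_i'\|_{L^2}=O_\epsilon(\sqrt\delta)$, and
$$\|\Delta_i\|_{L^2}\ge c_3-4\epsilon-O_\epsilon(\sqrt\delta)\ge c_3/2$$
for suitable $\epsilon$ and $\delta$. Therefore $V\ge\delta c_3^2/4>0$.

Since $F=n^{1+p/d}\mathcal W_n$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

Now $p=2$ and $d\le4$. We justify the linearization of [CLPS, AST] at the level of $G$, and then apply Efron–Stein to the remainder, as in [dBL].

Let $e_k$ be the $L^2(\rho)$-orthonormal eigenfunctions belonging to $\lambda_k$. We use three classical facts.

* Weyl's law: $\lambda_k\sim4\pi^2\big(k/(|B_1||D|)\big)^{2/d}$.
* $\sup_x\sum_{\lambda_k\le\lambda}e_k(x)^2\lesssim\lambda^{d/2}$, by the diagonal heat kernel bound [Da, §2.4].
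* $\|u\|_{H^2(D)}\lesssim\|\rho^{-1}\operatorname{div}(\rho\nabla u)\|_{L^2}$ for mean-zero Neumann solutions, because $D$ is convex and $\rho$ is Lipschitz [Gr, §3.2].

Put $\varphi_k=n^{-1/2}e_k(\cdot/L)$. These functions are orthonormal in $L^2(m)$, with eigenvalues $\ell_k=\lambda_k/L^2\asymp(k/n)^{2/d}$. Let $\zeta_k=\varphi_k/\ell_k$, extended to $\mathbb R^d$ by the dilated Stein extension operator of $D$. The three facts give
$$\sup_\Omega\sum_{k\le n}\zeta_k^2\lesssim\omega_n,\qquad\|\nabla\zeta_k\|_{L^2(\mathbb R^d)}^2\lesssim\ell_k^{-1},\qquad\Big\|\nabla^2\sum_{k\le n}u_k\zeta_k\Big\|_{L^2(\mathbb R^d)}\lesssim|u| .\tag{7.1}$$

**Proposition 11.** With $S_k=\sum_{i<n}\zeta_k(X_i)-\sum_{j\le n}\zeta_k(Y_j)$,
$$\Big\|G-2\sum_{k\le n}S_k\varphi_k\Big\|_2^2=o(\omega_n).$$

*Proof.* Let $\hat G_k=\int G\varphi_k\,dm$. Since $\nabla G=-2v$,
$$\mathbb E\sum_{k>n}\hat G_k^2\le\ell_n^{-1}\,\mathbb E\int|\nabla G|^2dm\lesssim n\|v\|_2^2=o(n\omega_n).$$
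It remains to show that $\mathbb E\sum_{k\le n}(\frac12\hat G_k-S_k)^2=o(n\omega_n)$.

**Step 1: linearization.** Let a star denote convolution with a fixed even mollifier. Fix a unit vector $u\in\mathbb R^n$ and put $\zeta=\sum_ku_k\zeta_k$. By (7.1), $\|\zeta-\zeta^*\|_{H^1(\mathbb R^d)}\lesssim1$. The function
$$\Theta(x)=\sup_{r\ge1}r^{-d}\int_{B(x,r)}|\nabla^2\zeta|$$
is tame, has $L^2(\mathbb R^d)$ norm $O(1)$, and satisfies $\mathcal M|\nabla^2\zeta^*|\lesssim\Theta$.

We have
$$\tfrac12\sum_ku_k\hat G_k=-\int v\cdot\nabla\zeta\,dm,\qquad\int\zeta^*d(m-\nu_a)=\int(\zeta^*-\zeta^*\circ T)\,dm.$$
By (2.1), the difference of these two quantities is
$$\lesssim\Big(\int|v|^2dm\Big)^{1/2}+\int|v|^2(\Theta+\Theta\circ T)\,dm .$$

Let $A(x)$ be the $\nu_a$-mass of the unit block containing $T(x)$. All norms $\|A\|_t$ are bounded, and
$$\int(\Theta\circ T)^2A^{-1}dm\le\sum_Q\sup_Q\Theta^2\lesssim1.$$
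So the square of the difference is $\lesssim\int(1+|v|^4(1+A))\,dm$, uniformly in $u$. Take the supremum over $u$ and then the expectation. Proposition 8(b) gives
$$\mathbb E\sum_{k\le n}\Big(\tfrac12\hat G_k-\int\zeta_k^*\,d(m-\nu_a)\Big)^2\lesssim n(1+\|v\|_s^4)=o(n\omega_n).$$

By (P3), $\mathbb E(\int\psi\,d(m-\nu_a))^2\le2\int\psi^2dm$ for deterministic $\psi$. So the stars can be removed at a cost $O(n)$. Since $\int\zeta_k\,dm=0$, it remains to show that
$$\mathbb E\sum_{k\le n}\Big(S_k+\int\zeta_k\,d\nu_a\Big)^2=o(n\omega_n).$$

**Step 2: an exact covariance.** Fix $\zeta=\zeta_k$. Write $S_k+\int\zeta\,d\nu_a=U-U'$, where
$$U=\sum_{i<n}\zeta(X_i),\qquad U'=\sum_j(1-a_j)\zeta(Y_j).$$
Both $\mathbb EU^2$ and $\mathbb EU'^2$ are at most $n\mathbb E\zeta(X)^2$, because $\operatorname{Var}a_j<1$.

By (P1), $\int\zeta\,d\nu_a$ is $n$ times the average of $\zeta(Y_{\sigma(n)})$ over $X_n$. Exchangeability then gives
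$$\mathbb E[UU']=-\mathbb E\sum_{i\ne l}\zeta(X_i)\zeta(Y_{\sigma(l)})=\mathbb E\sum_i\zeta(X_i)\zeta(Y_{\sigma(i)}).$$
The second equality holds because the sum over all pairs $(i,l)$ is a product of two independent centred sums. Hence $\mathbb E(U-U')^2\le n\,\mathbb E(\zeta(X)-\zeta(T(X)))^2$.

It now suffices to prove that
$$\mathcal Z=\sum_{k\le n}\big(\zeta_k(X)-\zeta_k(T(X))\big)^2$$
has mean $o(\omega_n)$. By (7.1), $\mathcal Z\lesssim\omega_n$. By (2.1), (P2), Cauchy–Schwarz and the maximal inequality,
$$\mathbb E\sqrt{\mathcal Z}\lesssim\|v\|_2\Big(\frac1n\sum_{k\le n}\ell_k^{-1}\Big)^{1/2}.$$
The right side is $O(1)$ for $d=4$, and at most a power of $\log n$ for $d=2,3$. In each case it is $o(\sqrt{\omega_n})$. So $\mathbb E\mathcal Z\lesssim\sqrt{\omega_n}\,\mathbb E\sqrt{\mathcal Z}=o(\omega_n)$. ∎

Let $\mathsf k(x,y)=\sum_{k\le n}\varphi_k(x)\varphi_k(y)/\ell_k$, and define
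$$\mathsf Q=\sum_{i\ne l}\big(\mathsf k(X_i,X_l)+\mathsf k(Y_i,Y_l)\big)-2\sum_{i,l}\mathsf k(X_i,Y_l).$$
The terms of $\mathsf Q$ that involve $X_n$ add up to $2\sum_{k\le n}S_k\varphi_k(X_n)$. By (P1), symmetry, Efron–Stein and Proposition 11,
$$\operatorname{Var}(F-\mathsf Q)=o(n\omega_n).\tag{7.2}$$

Put $\psi_k(i)=\varphi_k(X_i)-\varphi_k(Y_i)$ and $B_n=\sum_{k\le n}\ell_k^{-2}\asymp n\omega_n$. The diagonal term $-2\sum_i\mathsf k(X_i,Y_i)$ has variance $4B_n/n$, which is negligible. The rest of $\mathsf Q$ is the degenerate $U$-statistic
$$\mathsf Q'=\sum_{i\ne l}\mathsf h(i,l),\qquad\mathsf h(i,l)=\sum_{k\le n}\frac{\psi_k(i)\psi_k(l)}{\ell_k}.$$
Here $\mathbb E\mathsf h^2=4B_n/n^2$, so $\operatorname{Var}\mathsf Q'\sim8B_n$. Since $F=L^2n\mathcal W_n$, (7.2) reduces the theorem to finding the limit of
$$\frac{\mathsf Q'}{L^2}=\sum_{k\le n}\frac1{\lambda_k}\Big[\Big(\sum_i\psi_k(i)\Big)^2-\sum_i\psi_k(i)^2\Big].$$

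**Dimensions two and three.** The square brackets are orthogonal in $L^2$, and each has variance at most $8$. Any finite number of them converge jointly to the variables $2(\mathcal N_k^2-1)$. Since $\sum_k\lambda_k^{-2}<\infty$, the stated limit follows.

**Dimension four.** Weyl's law gives $\lambda_k^{-2}\sim|D|/(32\pi^2k)$. Hence $\operatorname{Var}(\mathsf Q'/L^2)\sim|D|\log n/(4\pi^2)$.

By Hall's theorem [Ha, Theorem 1], $\mathsf Q'$ is asymptotically normal provided that
$$\frac{\mathbb E\,\mathsf g^2+n^{-1}\mathbb E\,\mathsf h^4}{(\mathbb E\,\mathsf h^2)^2}\to0,\qquad\text{where }\mathsf g=\mathbb E[\mathsf h(1,3)\mathsf h(2,3)\mid X_1,Y_1,X_2,Y_2].$$
The first term of this ratio equals $\sum_{k\le n}\lambda_k^{-4}/(\sum_{k\le n}\lambda_k^{-2})^2$, which is $O(\log^{-2}n)$. The eigenfunction bound gives $|\mathsf h|\lesssim1$, so the second term is $\lesssim1/(n\mathbb E\mathsf h^2)=O(1/\log n)$. This proves Theorem 2. ∎

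## References

[AKT] M. Ajtai, J. Komlós, G. Tusnády, On optimal matchings, *Combinatorica* 4 (1984).

[AST] L. Ambrosio, F. Stra, D. Trevisan, A PDE approach to a 2-dimensional matching problem, *Probab. Theory Related Fields* 173 (2019).

[BCP] J. Bigot, E. Cazelles, N. Papadakis, Central limit theorems for entropy-regularized optimal transport on finite spaces and statistical applications, arXiv:1711.08947.

[BH] B. Bojarski, P. Hajłasz, Pointwise inequalities for Sobolev functions and some applications, *Studia Math.* 106 (1993).

[BJR] G. Bouchitté, C. Jimenez, M. Rajesh, A new $L^\infty$ estimate in optimal mass transport, *Proc. Amer. Math. Soc.* 135 (2007).

[CLPS] S. Caracciolo, C. Lucibello, G. Parisi, G. Sicuro, Scaling hypothesis for the Euclidean bipartite matching problem, *Phys. Rev. E* 90 (2014).

[Da] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge, 1989.

[dB+] E. del Barrio, A. González-Sanz, J.-M. Loubes, D. Rodríguez-Vítores, Distributional limit theory for optimal transport, arXiv:2505.19104.

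[dBGU] E. del Barrio, E. Giné, F. Utzet, Asymptotics for $L_2$ functionals of the empirical quantile process, *Bernoulli* 11 (2005).

[dBL] E. del Barrio, J.-M. Loubes, Central limit theorems for empirical transportation cost in general dimension, *Ann. Probab.* 47 (2019).

[De] A. Delalande, Nearly tight convergence bounds for semi-discrete entropic optimal transport, AISTATS 2022.

[Fe] S. Feng, Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher, arXiv:2610.14304.

[FM] S. Feng, G. Mordant, Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four, arXiv:2609.26597.

[Ga] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.

[GKRS] Z. Goldfeld, K. Kato, G. Rioux, R. Sadhu, Limit theorems for entropic optimal transport maps and the Sinkhorn divergence, arXiv:2207.08683.

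[GKT] M. Goldman, L. Koch, D. Trevisan, Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem, arXiv:2611.25660.

[GLN] A. González-Sanz, J.-M. Loubes, J. Niles-Weed, Weak limits of entropy regularized optimal transport; potentials, plans and divergences, arXiv:2207.07427.

[Gr] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.

[GS] N. García Trillos, D. Slepčev, On the rate of convergence of empirical measures in $\infty$-transportation distance, *Canad. J. Math.* 67 (2015).

[GT] M. Goldman, D. Trevisan, Convergence of asymptotic costs for random Euclidean matching problems, *Probab. Math. Phys.* 2 (2021).

[Ha] P. Hall, Central limit theorem for integrated square error of multivariate nonparametric density estimators, *J. Multivariate Anal.* 14 (1984).

[HH] P. Hall, C. C. Heyde, *Martingale Limit Theory and Its Application*, Academic Press, 1980.

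[KL] H. Kesten, S. Lee, The central limit theorem for weighted minimal spanning trees on random points, *Ann. Appl. Probab.* 6 (1996).

[KR] K. Krishnan, G. Ray, Uniqueness and CLTs for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$, preprint, 2024.

[Le] M. Ledoux, A fluctuation result in dual Sobolev norm for the optimal matching problem, preprint, 2019.

[SM] M. Sommerfeld, A. Munk, Inference for empirical Wasserstein distances on finite spaces, *J. R. Stat. Soc. B* 80 (2018).

[Xu] Y. Xu, Random matching between distinct distributions in two dimensions, arXiv:2610.40509.
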